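\documentclass[reqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Cube}{\mathcal{C}}
\newcommand{\Tri}{\mathcal{K}}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\val}{val}

\title[Sharp time bounds for finite-state verifiers]{Sharp time bounds for Arthur--Merlin games with finite-state verifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A two-way finite automaton that tosses public coins and consults a prover can recognize nonregular languages in exponential time. Dwork and Stockmeyer asked whether it can do so in polynomial expected time. We prove that it cannot. To recognize a nonregular language with bounded error, a verifier with $q$ states needs time $\exp(\Omega(n^{1/(2q+1)}))$ for infinitely many input lengths $n$.

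The exponent is sharp up to a constant factor, the transition probabilities may be arbitrary real numbers, and the bound persists when a second prover argues for rejection. The proof combines an entrywise perturbation bound with a signed count of approximate fixed points. It also yields tight lower bounds on the work space of a verifier.
\end{abstract}

\maketitle

\section{Introduction}

Randomness lets a two-way finite automaton recognize some nonregular languages~\cite{Fre}, but only very slowly~\cite{GW,DS90,KF}. The standard proof cuts the input into a prefix and a suffix, records the crossings of the cut as a Markov chain, and rounds the logarithms of the transition probabilities. Let $H_L(n)$ be the \emph{characteristic matrix} of the language $L$. Its rows and columns are indexed by the words of length at most $n$, and its $(x,y)$ entry is $1$ if $xy \in L$ and $0$ otherwise. If an automaton with $q$ states recognizes $L$ with bounded error in time $T$, the rounding argument gives
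\begin{equation}\label{eq: rows}
\#\{\text{distinct rows of } H_L(n)\} \leq O(\log T(2n))^{O(q^2)}.
\end{equation}
For a nonregular language, the left side is $\Omega(n)$ infinitely often, so $T$ is not polynomial.

Inequality~\eqref{eq: rows} becomes false in an Arthur--Merlin game, where the automaton consults a prover who sees its coins. Dwork and Stockmeyer~\cite{DS92} gave such a verifier for the binary words whose middle letter is $1$. Exponential time suffices for it, yet the characteristic matrix has exponentially many distinct rows. They asked whether Arthur--Merlin games with a finite-state verifier and polynomial expected time recognize only regular languages. This class is called $\mathrm{AM}(\text{ptime-2pfa})$ in~\cite{DS92} and 2NPFA-polytime in~\cite{CHPW}.

We answer the question affirmatively. Our main estimate replaces the number of rows by the real rank: a verifier with $q$ nonhalting states that recognizes $L$ in time $T$ satisfies
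\begin{equation}\label{eq: intro rank}
\rank H_L(n) \leq O(\log T(2n))^{2q+1}.
\end{equation}
It follows that if $L$ is not regular, then for some $b>0$,
\begin{equation}\label{eq: intro time}
T(n) \geq \exp\left(b\, n^{1/(2q+1)}\right) \quad \text{for infinitely many } n.
\end{equation}
These statements are Theorem~\ref{thm: verifier rank} and Corollary~\ref{cor: time}. Time is charged only to an honest prover on words of $L$, so they hold under the stricter conventions as well. Theorem~\ref{thm: sharp} shows that, for this measure of time, the exponent in~\eqref{eq: intro time} has the correct order in $q$.

The method has three further consequences. First, the bounds hold when a second prover argues for rejection, even if the provers move simultaneously. Thus two-way automata with existential, universal, and random states recognize only regular languages with bounded error in polynomial expected time. Second, this remains true with a work tape of length $o(\log\log n)$; see Corollary~\ref{cor: space}. Third, if the provers take turns, then both the palindromes and their complement require work space $\Omega(\log n)$, however much time is allowed; see Corollary~\ref{cor: no time}. Deterministic machines match both space bounds.

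The proof shares its entrywise viewpoint with the perturbation theory of Thiede, Van Koten, and Weare. For stochastic matrices $F, \tilde F$ bounded below by an irreducible substochastic matrix $S$, they bound the change in the invariant distribution $\pi$ by
\begin{equation}\label{eq: tvw}
\abs{\log \frac{\pi_m(\tilde F)}{\pi_m(F)}}
\leq \sum_{i \neq j} \abs{\log \frac{\tilde F_{ij} - S_{ij} + \mathbf{Q}_{ij}(S)}{F_{ij} - S_{ij} + \mathbf{Q}_{ij}(S)}},
\end{equation}
where $\mathbf{Q}_{ij}(S)$ is an escape probability~\cite[Theorem~3]{TVW}. In other words, an off-diagonal entry should be measured on a logarithmic scale that is cut off at a floor, and on that scale there is no condition number. A game has no single transition matrix to which~\eqref{eq: tvw} could be applied. However, the absorption probabilities $v$ of a chain solve
\begin{equation}\label{eq: harmonic}
\sum_{j \neq i} F_{ij} (v_j - v_i) = 0,
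\end{equation}
and here a relative error in $F_{ij}$ has the same effect as a relative error in $v_j - v_i$. We put a similar cut-off logarithmic scale on the \emph{differences between values}. This produces a small grid of candidate value vectors that does not depend on any strategy. A signed count of the cells containing approximate solutions then gives an exact low-rank formula for $H_L(n)$.

The closest earlier work, and the strongest result on the question known to us, is due to Condon, Hellerstein, Pottle, and Wigderson~\cite{CHPW}. They settled the case of a one-way head. For a two-way head and polynomial time, they fixed a good strategy of the prover on each accepted word and rounded the resulting chain. This covers the ones of $H_L(n)$ by polylogarithmically many all-one rectangles. They deduced that a nonregular language and its complement cannot \emph{both} have polynomial-time verifiers. A small cover of the ones does not imply regularity, since $\{0^l 1^m : l \neq m\}$ has a cover by $O(\log n)$ rectangles. Our estimate treats accepted and rejected words alike. We rely on another discovery of~\cite{CHPW}, that the characteristic matrix of a nonregular language has at least linear rank infinitely often.

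For automata without a prover, \eqref{eq: intro time} improves the exponent of order $q^{-2}$ that follows from~\eqref{eq: rows}. For automata with two alternating provers and no coins, regularity was proved in~\cite{LLS}. The space bound for palindromes with a single prover is due to~\cite{DS92}; Corollary~\ref{cor: no time} adds the complement and the second prover.

Relative perturbation bounds without a condition number were known before~\eqref{eq: tvw} for perturbations that preserve the zero pattern. See~\cite{GW,DS90,OC} for chains and~\cite{Sol} for stochastic games. They have been used to round strategies to floating point numbers when approximating game values~\cite{FM,BIT,ACSS}; see~\cite{AC} for recent progress on that problem. Our Theorem~\ref{thm: perturbation} belongs to this family of bounds. The signed count in Lemma~\ref{lem: degree} is a classical degree identity, related to the cubical Sperner lemma~\cite{Kuhn}. The new step is to combine the two into the rank bound of Theorem~\ref{thm: rank}.

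\section{Notation}\label{sec: notation}

Logarithms are natural, and $C$ denotes an absolute constant that may change between statements. For a language $L$ over a finite alphabet $\Sigma$, we write $r_L(n)$ for the rank of $H_L(n)$ over $\Real$.

A \emph{verifier} has a finite set $Q$ of nonhalting states, an accepting state, and a rejecting state. We put $q := \abs{Q}$. On input $w$, its read-only tape holds ${\vdash} w {\dashv}$, and it starts on $\vdash$ in a fixed state of $Q$. At each step two players, Merlin and his opponent, simultaneously choose actions $a$ and $b$ from finite sets determined by the state and the scanned symbol. The next state and a head movement in $\{-1,0,1\}$ are then drawn from a distribution determined by the state, the symbol, $a$, and $b$. The head never passes the endmarkers. Both players see the whole history and may randomize.

A verifier is \emph{turn-based} if, for each state and symbol, at most one player has more than one action. The Arthur--Merlin verifiers of~\cite{DS92,CHPW} are those in which the opponent never has a choice.

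Let $\tau$ be the time of acceptance, with $\tau = \infty$ if the verifier never accepts. Define
\begin{equation*}
\acc_T(w) := \sup \inf \P[\tau \leq T]
\quad \text{and} \quad
\acc_\infty(w) := \sup \inf \P[\tau < \infty],
\end{equation*}
where the supremum is over Merlin's strategies and the infimum is over his opponent's.

\begin{definition}\label{def: recognition}
Let $T$ be a nondecreasing function with $T \geq 1$. A verifier \emph{recognizes $L$ in time $T$} if there are a threshold $\theta \in (0,1)$ and a gap $\gamma \in (0,1/2]$ such that
\begin{equation}\label{eq: recognition}
\acc_{T(\abs{w})}(w) \geq \theta + \gamma \ \text{ for } w \in L,
\qquad
\acc_\infty(w) \leq \theta - \gamma \ \text{ for } w \notin L.
\end{equation}
Recognition \emph{with no time bound} means~\eqref{eq: recognition} with $T = \infty$.
\end{definition}

\begin{remark}\label{rem: expected time}
Suppose that a verifier has error at most $\epsilon < 1/2$, and that on words of $L$ Merlin achieves this error in expected time at most $T_0(\abs{w})$. By Markov's inequality, \eqref{eq: recognition} holds with $\theta = 1/2$, $\gamma = (1/2 - \epsilon)/2$, and $T = \lceil T_0/\gamma \rceil$. Hence polynomial expected time is a special case of polynomial time in our sense.
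\end{remark}

In the next two sections, $\Omega = \{1, \dots, k\}$ and $\bar\Omega = \Omega \cup \{\bot, \top\}$. The two extra indices stand for rejection and acceptance. We write $e \in \Real^{\bar\Omega}$ for the all-ones vector and $\1_\Omega$ for the indicator of $\Omega$. Inequalities between vectors are entrywise, and
\begin{equation*}
\Cube := \{ v \in [0,1]^{\bar\Omega} : v_\bot = 0,\ v_\top = 1\}.
\end{equation*}

\section{Entrywise perturbation bounds for game values}\label{sec: perturbation}

We need only three facts about the way in which the value of a game depends on its terminal payoffs, so we take them as a definition.

\begin{definition}\label{def: mean}
Let $\lambda \in (0,1)$. A function $f : \Real^{\bar\Omega} \to \Real$ is a \emph{$\lambda$-mean} if
\begin{enumerate}
\item[(i)] $f(u) \leq f(v)$ whenever $u \leq v$;
\item[(ii)] $f(\alpha v + t e) = \alpha f(v) + t$ for all $\alpha > 0$ and $t \in \Real$;
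\item[(iii)] $f(v + t \1_\Omega) \leq f(v) + (1-\lambda) t$ for all $t \geq 0$.
\end{enumerate}
\end{definition}

Fix $\lambda$-means $f_1, \dots, f_k$. Property~(ii) gives $f_i(0) = 0$ and $f_i(e) = 1$, so $0 \leq f_i \leq 1$ on $\Cube$. By~(i) and~(iii), replacing each $v_i$ by $f_i(v)$ is a contraction of $\Cube$ in the maximum norm. Hence there is exactly one $v^* \in \Cube$ with
\begin{equation*}
v_i^* = f_i(v^*) \quad \text{for all } i \in \Omega.
\end{equation*}
We call $v^*$ the \emph{value vector}. We first record the usual estimate, whose condition number is $1/\lambda$.

\begin{lemma}\label{lem: comparison}
Let $\eta \geq 0$. Suppose that $w \in \Real^{\bar\Omega}$ satisfies $w_\bot \leq 0$, $w_\top \leq 1$, and $w_i \leq f_i(w) + \eta$ for all $i \in \Omega$. Then $w \leq v^* + (\eta/\lambda) e$.
\end{lemma}

\begin{proof}
Let $t := \max_{i \in \Omega} (w_i - v^*_i)$. We may assume $t > 0$. Since $w \leq v^* + t \1_\Omega$, an index $i$ attaining the maximum satisfies
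\begin{equation*}
v_i^* + t \leq f_i(w) + \eta \leq v_i^* + (1-\lambda) t + \eta.
\end{equation*}
Thus $t \leq \eta/\lambda$.
\end{proof}

In our application, $1/\lambda$ is comparable to the running time. A grid based on Lemma~\ref{lem: comparison} alone would have $T^{O(k)}$ points, which is too many. The next definition describes much larger errors that are still harmless.

\begin{definition}\label{def: close}
For $u, v \in \Cube$, we say that $u$ is \emph{$(\delta,\eta)$-close} to $v$ if
\begin{equation*}
\abs{(u_j - u_i) - (v_j - v_i)} \leq \delta \abs{v_j - v_i} + \eta
\quad \text{for all } i,j \in \bar\Omega.
\end{equation*}
\end{definition}

\begin{theorem}\label{thm: perturbation}
Let $v \in \Cube$, $\delta \in (0,1)$, and $\eta \geq 0$. Suppose that for each $i \in \Omega$ there are vectors $u, u' \in \Cube$, possibly depending on $i$, which are $(\delta,\eta)$-close to $v$ and satisfy
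\begin{equation*}
f_i(u) \geq u_i \quad \text{and} \quad f_i(u') \leq u'_i.
\end{equation*}
Then
\begin{equation*}
\max_{i \in \Omega} \abs{v_i - v_i^*} \leq 2k\delta + \frac{\eta}{\lambda}.
\end{equation*}
\end{theorem}

\begin{proof}
We absorb the relative errors by applying a slightly convex function to $v$. Put $\rho := (1-\delta)/(1+\delta)$, and for $t \in [0,1]$ define
\begin{equation*}
N(t) := \#\{ j \in \Omega : v_j > t\}
\quad \text{and} \quad
\phi(t) := \int_0^t \rho^{N(r)} \, dr.
\end{equation*}
Since $\rho^k t \leq \phi(t) \leq t$,
\begin{equation}\label{eq: phi error}
0 \leq t - \phi(t) \leq 1 - \rho^k \leq 2k\delta.
\end{equation}
Let $w_j := \phi(v_j)$ for $j \in \bar\Omega$. Then $w_\bot = 0$ and $w_\top \leq 1$.

Fix $i \in \Omega$, and set $\alpha := \rho^{N(v_i)}/(1+\delta) \in (0,1]$. For $r \geq v_i$ we have $N(r) \leq N(v_i)$, so the integrand is at least $(1+\delta)\alpha$. For $r < v_i$ we have $N(r) \geq N(v_i) + 1$, so the integrand is at most $(1-\delta)\alpha$. With $u$ as in the hypothesis, it follows that for every $j \in \bar\Omega$,
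\begin{equation*}
w_j - w_i \geq \alpha \left( v_j - v_i + \delta \abs{v_j - v_i} \right)
\geq \alpha (u_j - u_i - \eta).
\end{equation*}
That is, $w \geq \alpha u + (w_i - \alpha u_i - \alpha \eta) e$. Properties~(i) and~(ii) give
\begin{equation*}
f_i(w) \geq w_i + \alpha (f_i(u) - u_i - \eta) \geq w_i - \eta.
\end{equation*}
This holds for every $i \in \Omega$. By Lemma~\ref{lem: comparison} and~\eqref{eq: phi error},
\begin{equation*}
v \leq v^* + (2k\delta + \eta/\lambda) e.
\end{equation*}

For the opposite inequality, exchange the roles of $\bot$ and $\top$ and consider the functions $\hat f_i(z) := 1 - f_i(e - z)$. They are $\lambda$-means with value vector $e - v^*$. The vector $e - u'$ is $(\delta,\eta)$-close to $e - v$, and $\hat f_i(e - u') \geq 1 - u_i'$. The inequality already proved therefore applies to $e - v$.
\end{proof}

\begin{remark}\label{rem: relation}
Suppose that $f_i(v) = \sum_j F_{ij} v_j$ and that $u$ is $(\delta,0)$-close to $v$. Then
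\begin{equation*}
f_i(u) - u_i = \sum_{j \neq i} \tilde F_{ij} (v_j - v_i)
\quad \text{for some } \tilde F \text{ with } \lvert \tilde F_{ij} - F_{ij} \rvert \leq \delta F_{ij}.
\end{equation*}
So for a chain, passing from $v$ to $u$ amounts to a relative perturbation of the off-diagonal entries in~\eqref{eq: harmonic}. This explains why the term $2k\delta$, like~\eqref{eq: tvw}, has no condition number. The parameter $\eta$ provides the floor of the logarithmic scale.
\end{remark}

\section{Global rank bounds}\label{sec: rank}

We now divide the equations for $v^*$ between two parties and study the value as a function of both parties' data. The first task is to build a small grid on which neighboring points are close in the sense of Definition~\ref{def: close}.

For a positive integer $R$, let $\Tri$ be the standard triangulation of $[0,R]^k$; see~\cite{Kuhn}. A simplex of $\Tri$ has vertices $z^0, \dots, z^k$, where $z^0 \in \{0, \dots, R-1\}^k$ and the increments $z^l - z^{l-1}$ are the $k$ standard basis vectors in some order. We call $z^0$ its \emph{base vertex}. There are $k! R^k$ simplices, each of volume $1/k!$.

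\begin{lemma}\label{lem: grid}
Let $\delta, \eta \in (0,1)$, and let
\begin{equation}\label{eq: R}
R := \left\lceil \frac{8(k+1)}{\delta} \log \frac{2(k+1)}{\eta} \right\rceil.
\end{equation}
There is a map $z \mapsto v(z)$ from $\{0, \dots, R\}^k$ to $\Cube$ with the following properties.
\begin{enumerate}
\item[(a)] If $z_i = 0$, then $v_i(z) = 0$. If $z_i = R$, then $v_i(z) = 1$.
\item[(b)] If $z$ and $z'$ are vertices of one simplex of $\Tri$, then $v(z')$ is $(\delta,\eta)$-close to $v(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h := \delta/4$, and extend each $z$ by $z_\bot := 0$ and $z_\top := R$. List $\bar\Omega$ as $i_0 = \bot, i_1, \dots, i_k, i_{k+1} = \top$ in nondecreasing order of $z$. For $0 \leq l \leq k$, let
\begin{equation*}
d_l := z_{i_{l+1}} - z_{i_l}
\quad \text{and} \quad
g_l := (1+h)^{d_l} - 1.
\end{equation*}
With $G := g_0 + \dots + g_k$, define
\begin{equation*}
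v_{i_l}(z) := \frac{g_0 + \dots + g_{l-1}}{G} \quad \text{for } 0 \leq l \leq k+1.
\end{equation*}
Since $g_l = 0$ when $d_l = 0$, the definition does not depend on how ties are broken, and~(a) holds. Some $d_l$ is at least $R/(k+1)$, and $\log(1+h) \geq \delta/8$. Therefore
\begin{equation}\label{eq: G large}
G \geq \frac{2(k+1)}{\eta} - 1 \geq \frac{k+1}{\eta}.
\end{equation}

Let $z$ and $z'$ be vertices of one simplex, and mark the quantities belonging to $z'$ with primes. The entries of $z' - z$ all lie in $\{0,1\}$ or all lie in $\{0,-1\}$. Hence the integers $z_j - z_i$ and $z'_j - z'_i$ differ by at most one, and they cannot have strictly opposite signs. Sorting by $z + z'$ thus gives one list that serves for both points. For this list $\abs{d_l - d_l'} \leq 1$, so
\begin{equation*}
\abs{g_l - g_l'} \leq h \left( \min\{g_l, g_l'\} + 1 \right).
\end{equation*}
Summing over $l$ and using~\eqref{eq: G large}, we obtain $\abs{G - G'} \leq 2hG'$. In particular, $G \leq 2G'$.

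If $i$ precedes $j$ in the list, then $v_j(z) - v_i(z) = E/G$ and $v_j(z') - v_i(z') = E'/G'$, where $E$ and $E'$ are the sums of $g_l$ and $g'_l$ over the same interval. We have
\begin{align*}
\abs{\frac{E'}{G'} - \frac{E}{G}}
&\leq \frac{\abs{E' - E}}{G'} + \frac{E}{G} \, \frac{\abs{G - G'}}{G'} \\
&\leq \frac{h(E + k+1)}{G'} + 2h \frac{E}{G}
\leq 4h \frac{E}{G} + \eta,
\end{align*}
which proves~(b).
\end{proof}

Many simplices may contain approximate solutions, and their number varies with the equations. Counted with suitable signed weights, however, they always have the same total.

\begin{lemma}\label{lem: degree}
Let $\beta_1, \dots, \beta_k$ be continuous functions on $[0,R]^k$ that are affine on each simplex of $\Tri$. Suppose that $\beta_i = 0$ on the face $z_i = 0$ and $\beta_i = 1$ on the face $z_i = R$. Let $J_\Delta$ be the matrix whose $i$th row is the gradient of $\beta_i$ on $\Delta$. Then
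\begin{equation*}
\frac{1}{k!} \sum_{\Delta \in \Tri} \det J_\Delta = 1.
\end{equation*}
\end{lemma}

\begin{proof}
The left side is the integral of $d\beta_1 \wedge \dots \wedge d\beta_k$ over the cube. We claim that it does not change when one function $\beta_i$ is replaced by $z_i/R$. Let $\psi := \beta_i - z_i/R$. Up to sign, the change is $\sum_\Delta \int_\Delta d\omega$, where
\begin{equation*}
\omega := \psi \bigwedge_{j \neq i} d\beta_j.
\end{equation*}
Apply Stokes' theorem on each simplex. The pullback of $\omega$ to a facet depends only on the restrictions of $\psi$ and the $\beta_j$ to that facet. Hence the two contributions of an interior facet cancel. On the faces $z_i \in \{0,R\}$, the function $\psi$ vanishes. On the faces $z_j \in \{0,R\}$ with $j \neq i$, the function $\beta_j$ is constant, so $d\beta_j$ pulls back to zero. This proves the claim.

The replacement preserves the hypotheses, so we may make it for each $i$ in turn. The integrand then becomes the constant $R^{-k}$, and the integral is one.
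\end{proof}

Together with Theorem~\ref{thm: perturbation}, the two lemmas give our central estimate.

\begin{theorem}\label{thm: rank}
Let $\Omega$ be the disjoint union of $A$ and $B$, and let $X$ and $Y$ be finite sets. Suppose that each $x \in X$ determines $\lambda$-means $(f_i^x)_{i \in A}$ and each $y \in Y$ determines $\lambda$-means $(f_i^y)_{i \in B}$. Let $v^*(x,y)$ be the value vector of the combined system. Fix $o \in \Omega$, $\theta \in \Real$, and $\gamma \in (0,1]$. Suppose that $H \in \{0,1\}^{X \times Y}$ satisfies
\begin{equation*}
v_o^*(x,y) \geq \theta \ \text{ if } H_{xy} = 1,
\qquad
v_o^*(x,y) \leq \theta - \gamma \ \text{ if } H_{xy} = 0.
\end{equation*}
Then
\begin{equation*}
\rank H \leq \left( \frac{C k^3}{\gamma} \log \frac{2k}{\gamma \lambda} \right)^k.
\end{equation*}
\end{theorem}

\begin{proof}
Take $\delta := \gamma/(12k)$ and $\eta := \gamma\lambda/6$, so that $2k\delta + \eta/\lambda = \gamma/3$. Let $R$ and $v(z)$ be given by Lemma~\ref{lem: grid}. Let $\Tri^+$ be the set of simplices whose base vertex satisfies $v_o(z^0) > \theta - \gamma/2$. None of these objects depends on $x$ or $y$.

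Fix $(x,y)$, and write $f_1, \dots, f_k$ for the combined system. At each grid point, define
\begin{equation*}
\beta_i(z) :=
\begin{cases}
1 & \text{if } z_i = R, \\
1 & \text{if } 0 < z_i < R \text{ and } f_i(v(z)) \leq v_i(z), \\
0 & \text{otherwise.}
\end{cases}
\end{equation*}
By Lemma~\ref{lem: grid}(a) and the bound $0 \leq f_i \leq 1$ on $\Cube$, every grid point satisfies
\begin{equation}\label{eq: labels}
f_i(v(z)) \geq v_i(z) \ \text{ if } \beta_i(z) = 0,
\qquad
f_i(v(z)) \leq v_i(z) \ \text{ if } \beta_i(z) = 1.
\end{equation}
Extend each $\beta_i$ affinely over the simplices. The extensions satisfy the hypotheses of Lemma~\ref{lem: degree}. Denote the matrices of that lemma by $J_\Delta(x,y)$.

Suppose that $\det J_\Delta(x,y) \neq 0$. Then no row vanishes, so each $\beta_i$ takes both values $0$ and $1$ on the vertices of $\Delta$. By~\eqref{eq: labels} and Lemma~\ref{lem: grid}(b), Theorem~\ref{thm: perturbation} applies to $v(z^0)$, where $z^0$ is the base vertex of $\Delta$. Thus
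\begin{equation*}
\abs{v_o(z^0) - v_o^*(x,y)} \leq \gamma/3.
\end{equation*}
Consequently, if $H_{xy} = 1$, every simplex with nonzero determinant belongs to $\Tri^+$. If $H_{xy} = 0$, no such simplex belongs to $\Tri^+$. Lemma~\ref{lem: degree} now gives the exact formula
\begin{equation}\label{eq: formula}
H_{xy} = \frac{1}{k!} \sum_{\Delta \in \Tri^+} \det J_\Delta(x,y).
\end{equation}

The $i$th row of $J_\Delta(x,y)$ is determined by $f_i$. So the rows in $A$ depend only on $x$, and the rows in $B$ depend only on $y$. Laplace expansion along the rows in $A$ writes $\det J_\Delta(x,y)$ as a sum of at most $2^k$ terms, each a function of $x$ times a function of $y$. By~\eqref{eq: formula},
\begin{equation*}
\rank H \leq 2^k k! R^k \leq (2kR)^k.
\end{equation*}
Finally, \eqref{eq: R} gives $R \leq C k^2 \gamma^{-1} \log(2k/(\gamma\lambda))$.
\end{proof}

\section{Time and space bounds for verifiers}\label{sec: verifiers}

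To apply Theorem~\ref{thm: rank}, we discount the game and cut the tape in two. A nonhalting \emph{configuration} consists of a state in $Q$ and a head position. We merge all accepting configurations into $\top$ and all rejecting ones into $\bot$. Let $P(c' \mid c,a,b)$ denote the transition probabilities between configurations, and let $\val$ denote the minimax value of a matrix game. For $\lambda \in (0,1)$ and a nonhalting configuration $c$, consider the equation
\begin{equation}\label{eq: shapley}
U(c) = \lambda U(\bot) + (1-\lambda) \val_{a,b} \left[ \sum_{c'} P(c' \mid c,a,b) \, U(c') \right].
\end{equation}
By Shapley's theorem~\cite{Sha}, these equations have a unique solution with $U(\bot) = 0$ and $U(\top) = 1$. The solution takes values in $[0,1]$, and at the initial configuration it equals
\begin{equation*}
V_\lambda(w) := \sup \inf \E \left[ (1-\lambda)^\tau \right].
\end{equation*}
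Since $\1_{\{\tau \leq T\}} - \lambda T \leq (1-\lambda)^\tau \leq \1_{\{\tau < \infty\}}$, we have
\begin{equation}\label{eq: sandwich}
\acc_T(w) - \lambda T \leq V_\lambda(w) \leq \acc_\infty(w).
\end{equation}

\begin{lemma}\label{lem: cut}
Fix a verifier and $\lambda \in (0,1)$. There are a set $\Omega$ of size $2q+1$, a partition $\Omega = A \cup B$, an index $o$, and $\lambda$-means $(f^x_i)_{i \in A}$ and $(f^y_i)_{i \in B}$ for $x,y \in \Sigma^*$, such that
\begin{equation*}
v_o^*(x,y) = V_\lambda(xy) \quad \text{for all } x,y \in \Sigma^*.
\end{equation*}
\end{lemma}

\begin{proof}
Let $A := \{o\} \cup (Q \times \{\text{left}\})$ and $B := Q \times \{\text{right}\}$. Divide the tape into ${\vdash} x$ and $y {\dashv}$, numbering the cells from the cut. Associate a configuration $c_i$ with each $i \in \Omega$ as follows. The index $o$ stands for the initial configuration. The index $(p,\text{left})$ stands for state $p$ on the last cell of ${\vdash} x$, and $(p,\text{right})$ stands for state $p$ on the first cell of $y {\dashv}$.

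Let $D$ be the set of nonhalting configurations with the head on ${\vdash} x$. A step from $D$ leads into $D$, to $\bot$, to $\top$, or to some $c_j$ with $j \in B$. Given $v \in \Real^{\bar\Omega}$, prescribe
\begin{equation*}
U(\bot) = v_\bot, \quad U(\top) = v_\top, \quad U(c_j) = v_j \ \text{ for } j \in B,
\end{equation*}
and impose~\eqref{eq: shapley} for $c \in D$. The operation $\val$ is monotone and commutes with increasing affine maps, so it is nonexpansive in the maximum norm. The right side of~\eqref{eq: shapley} is therefore a contraction of $\Real^D$, and there is a unique solution $U$. Define $f_i^x(v) := U(c_i)$ for $i \in A$. This function does not depend on $y$.

We check Definition~\ref{def: mean}. Property~(i) follows by iterating the contraction, which is monotone in both $U$ and $v$. Property~(ii) follows from uniqueness, because $\alpha U + t$ solves the equations with data $\alpha v + te$. For~(iii), replace $v$ by $v + t\1_\Omega \leq v + te$. By the same two arguments, every $U(c')$ increases by at most $t$. Since $U(\bot)$ is unchanged, \eqref{eq: shapley} shows that $U(c_i)$ increases by at most $(1-\lambda)t$.

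Define $f_i^y$ for $i \in B$ in the same way on $y{\dashv}$, with data prescribed at $\bot$, $\top$, and the configurations indexed by $Q \times \{\text{left}\}$.

Finally, let $U$ solve~\eqref{eq: shapley} on the whole tape with $U(\bot) = 0$ and $U(\top) = 1$. Define $v \in \Cube$ by $v_i := U(c_i)$. The restrictions of $U$ solve the two problems above with data $v$. By uniqueness, $v_i = f_i^x(v)$ for $i \in A$ and $v_i = f_i^y(v)$ for $i \in B$. Hence $v = v^*(x,y)$, and $v_o = V_\lambda(xy)$.
\end{proof}

We state the rank bound for one value of $n$ at a time, so that the number of states may later grow with $n$.

\begin{theorem}\label{thm: verifier rank}
Suppose that a verifier with $q$ nonhalting states satisfies~\eqref{eq: recognition} for all words of length at most $2n$. Then, with $k = 2q+1$,
\begin{equation*}
r_L(n) \leq \left( \frac{C k^3}{\gamma} \log \frac{2k\,T(2n)}{\gamma} \right)^{k}.
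\end{equation*}
\end{theorem}

\begin{proof}
Let $\lambda := \gamma/T(2n)$, and let $\abs{x}, \abs{y} \leq n$. By~\eqref{eq: recognition} and~\eqref{eq: sandwich}, we have $V_\lambda(xy) \geq \theta$ if $xy \in L$ and $V_\lambda(xy) \leq \theta - \gamma$ otherwise. By Lemma~\ref{lem: cut}, Theorem~\ref{thm: rank} applies to $H_L(n)$. It remains to note that $\log(2k/(\gamma\lambda)) \leq 2 \log (2k\,T(2n)/\gamma)$.
\end{proof}

The opposing estimate is a weak form of the rank theorem of~\cite{CHPW}. Appendix~\ref{app: hankel} contains a short proof of this form.

\begin{lemma}\label{lem: hankel}
If $L$ is not regular, then $r_L(n) > n/6$ for infinitely many $n$.
\end{lemma}

\begin{corollary}\label{cor: time}
If a verifier with $q$ nonhalting states recognizes a nonregular language in time $T$, then there is $b > 0$ such that
\begin{equation*}
T(n) \geq \exp \left( b\, n^{1/(2q+1)} \right) \quad \text{for infinitely many } n.
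\end{equation*}
In particular, $\mathrm{AM}(\textup{ptime-2pfa})$ is exactly the class of regular languages.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm: verifier rank} and Lemma~\ref{lem: hankel}, infinitely many $n$ satisfy
\begin{equation*}
\log T(2n) \geq \frac{\gamma}{Ck^3} \left( \frac{n}{6} \right)^{1/k} - \log \frac{2k}{\gamma}.
\end{equation*}
This proves the first claim. The second follows from Remark~\ref{rem: expected time}, since deterministic automata recognize all regular languages in linear time.
\end{proof}

Now give the verifier a Turing machine work tape, visible to both players. Let $s \geq 1$ be nondecreasing. We say that the verifier uses \emph{space $s$} if every play on an input of length $n$ visits at most $s(n)$ work cells.

\begin{corollary}\label{cor: space}
If a verifier recognizes $L$ in space $s$ and time $T \geq 16$, then
\begin{equation}\label{eq: space rank}
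r_L(n) \leq (\log T(2n))^{2^{O(s(2n))}}.
\end{equation}
In particular, if $s(n) = o(\log\log n)$ and $T$ is polynomial or quasipolynomial, then $L$ is regular.
\end{corollary}

\begin{proof}
For words of length at most $2n$, store the work tape and its head position in the finite control. This gives a verifier with $2^{O(s(2n))}$ states, so~\eqref{eq: space rank} follows from Theorem~\ref{thm: verifier rank}. Under the additional hypotheses, the logarithm of the right side of~\eqref{eq: space rank} is $(\log n)^{o(1)}$. Hence $r_L(n) \leq n/6$ for large $n$, and Lemma~\ref{lem: hankel} applies.
\end{proof}

The condition on $s$ is optimal, because deterministic machines recognize nonregular languages in space $O(\log\log n)$ and polynomial time~\cite{SHL}. For turn-based verifiers, we also obtain a rank bound with no assumption on time.

\begin{corollary}\label{cor: no time}
If a turn-based verifier recognizes $L$ in space $s$ with no time bound, then
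\begin{equation*}
r_L(n) \leq n^{2^{O(s(2n))}} \quad \text{for } n \geq 2.
\end{equation*}
In particular, the binary palindromes and their complement both require $s(n) = \Omega(\log n)$.
\end{corollary}

\begin{proof}
Let $\mu > 0$ be the least nonzero transition probability. Let $N = n 2^{O(s(2n))}$ bound the number of nonhalting configurations on words of length at most $2n$, and fix such a word $w$. In a finite turn-based stochastic reachability game, the maximizer has an optimal strategy that is deterministic and depends only on the current position~\cite{LL,Con}. Fix such a strategy for Merlin.

Put $W_0 := \{\top\}$. Obtain $W_{t+1}$ from $W_t$ by adding each nonhalting configuration from which every action of the opponent leads into $W_t$ with positive probability. These sets stabilize at $W := W_N$. From any configuration in $W$, acceptance occurs within $N$ steps with probability at least $\mu^N$, whatever the opponent does. From a configuration outside $W$, the opponent can stay outside $W$ forever.

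Fix any strategy of the opponent, and let $\zeta$ be the first time the play is outside $W \setminus \{\top\}$. Then $\P[\zeta > mN] \leq (1 - \mu^N)^m$. Moreover, $\P[\tau = \zeta < \infty] \geq \acc_\infty(w)$. Indeed, Merlin's strategy is optimal, and the opponent could prevent acceptance as soon as the play leaves $W$. Therefore
\begin{equation*}
\acc_{mN}(w) \geq \acc_\infty(w) - (1 - \mu^N)^m.
\end{equation*}
Take $m := \lceil \mu^{-N} \log(2/\gamma) \rceil$. Then~\eqref{eq: recognition} holds on words of length at most $2n$, with gap $\gamma/2$ and with $\log T = O(N)$. The rank bound follows from Theorem~\ref{thm: verifier rank}, as in Corollary~\ref{cor: space}.

For palindromes, the rows and columns indexed by words of length exactly $n$ form a permutation matrix of order $2^n$. Thus $r_L(n) \geq 2^n$, and the rank for the complement is at least $2^n - 1$. In either case $2^{O(s(2n))} \log n = \Omega(n)$.
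\end{proof}

\section{The slow counter example}\label{sec: example}

We finish with a family of languages for which Corollary~\ref{cor: time} is nearly attained. The construction combines Freivalds' equality test~\cite{Fre} with the familiar device of a word that lists the successive values of a counter~\cite{SHL}. The counter grows so slowly that the first mistake in any word involves a small number.

\begin{theorem}\label{thm: sharp}
For every $d \geq 1$, some Arthur--Merlin verifier with $O(d)$ states and fair coins recognizes a nonregular language in time $\exp(O(n^{1/d}))$. The constant in the time bound depends on $d$.
\end{theorem}

\begin{remark}
Time in Theorem~\ref{thm: sharp} has the meaning of Definition~\ref{def: recognition}. We make no claim about how long this verifier runs with a dishonest prover.
\end{remark}

\subsection{The language}

List the integer tuples $m_1 \geq \dots \geq m_d \geq 0$ in lexicographic order. Given a tuple, let $j$ be the largest index such that $j = 1$ or $m_j \neq m_{j-1}$. The next tuple is then $(m_1, \dots, m_{j-1}, m_j + 1, 0, \dots, 0)$. Encode the given tuple by the \emph{row}
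\begin{equation*}
1^{m_1} \sigma_1 \cdots 1^{m_d} \sigma_d,
\quad \text{where } \sigma_1 \cdots \sigma_d = \mathsf{K}^{j-1} \mathsf{I} \mathsf{Z}^{d-j}.
\end{equation*}
The marks stand for keep, increment, and zero. We call $1^m \sigma$ a \emph{block} with \emph{count} $m$. A word is \emph{legal} if it consists of the first $t$ rows, for some $t \geq 1$. Let $L_d$ be the set of illegal words. The gaps between the lengths of consecutive legal words tend to infinity. By the pumping lemma, the set of legal words is not regular, and so neither is $L_d$.

Call a word \emph{well formed} if it consists of one or more rows of $d$ blocks, the marks of each row belong to $\mathsf{K}^* \mathsf{I} \mathsf{Z}^*$, and all counts in the first row are zero. By induction on the rows, a well-formed word is legal exactly when every block satisfies the following conditions.
\begin{enumerate}
\item If its mark is $\mathsf{Z}$, its count equals that of the preceding block. If its mark is $\mathsf{I}$ and it is not first in its row, the two counts differ.
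\item If there is a block $1^m \sigma$ located $d$ places earlier, then its own count is $m$, $m+1$, or $0$ according as $\sigma$ is $\mathsf{K}$, $\mathsf{I}$, or $\mathsf{Z}$.
\end{enumerate}

\subsection{Freivalds' equality test}

To compare integers $l, l' \geq 1$, first report ``unequal'' if they differ modulo four. Otherwise, play rounds in which one side tosses $l$ coins and the other tosses $l'$ coins. A side \emph{wins} a round if its coins are all heads and those of the other side are not. Stop after three rounds have been won, and report ``unequal'' exactly when the same side won all three.

If $l = l'$, the report is wrong with probability $1/4$. If $l' \geq l + 4$, then, given that a round is won, the side with $l'$ coins wins it with probability at most
\begin{equation*}
\frac{2^{-l'} (1 - 2^{-l})}{2^{-l} (1 - 2^{-l'})} \leq \frac{1}{16}.
\end{equation*}
The report is then wrong with probability at most $3/16$, and the case $l \geq l'+4$ is symmetric. Each round is won with probability at least $2^{-\min\{l,l'\} - 1}$, so the expected number of rounds is $O(2^{\min\{l,l'\}})$.

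\subsection{The verifier and its running time}

\begin{proof}[Proof of Theorem~\ref{thm: sharp}]
In one deterministic pass, the verifier checks whether the input is well formed, and it accepts if not. In a second pass, Merlin selects a block and one of the conditions that apply to it. The verifier rejects if he selects nothing.

A condition requiring count zero is checked directly. Every other condition compares the selected block with the block located $1$ or $d$ places earlier. In that case the verifier runs the equality test on the lengths of the two blocks, marks included. It adds one to the earlier length when the condition prescribes an increment. It accepts exactly when the result indicates a violation. Tracking the position within a row, or moving between the two blocks, requires a counter of size $O(d)$. These tasks occur in separate phases, and all other memory is bounded. So the verifier has $O(d)$ states.

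A legal word violates no condition, so it is accepted with probability at most $1/4$. On a well-formed illegal word of length $n$, let Merlin select the first block that violates a condition. The verifier then accepts with probability at least $3/4$.

All counts before this block are correct. Hence, if the test uses an earlier block with count $m$, then $m$ is an entry of one of the first $n$ tuples. That tuple is preceded by all tuples with entries less than $m$, and there are
\begin{equation*}
\binom{m+d-1}{d} \geq \left( \frac{m}{d} \right)^d
\end{equation*}
of these. Thus $m \leq d n^{1/d}$. Each round takes $O(n)$ steps, so the expected running time is $O(n 2^{d n^{1/d}})$. By Markov's inequality, the verifier accepts within twelve times this bound with probability at least $2/3$. Hence~\eqref{eq: recognition} holds with $\theta = 1/2$ and $\gamma = 1/6$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem: hankel}}\label{app: hankel}

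\begin{proof}
We use the standard linear representations of functions on words~\cite{Sch}. A function $g : \Sigma^* \to \Real$ has a \emph{representation of dimension $r$} if
\begin{equation*}
g(\sigma_1 \cdots \sigma_t) = \xi (M_{\sigma_t} \cdots M_{\sigma_1} u)
\end{equation*}
for a vector $u$, a linear functional $\xi$, and linear maps $M_\sigma$ on a space of dimension $r$. The spans of the vectors $M_{\sigma_l} \cdots M_{\sigma_1} u$ with $l \leq t$ increase with $t$, and they are constant once two consecutive spans agree. So if $g$ vanishes on all words of length at most $r$, it vanishes identically. Taking a difference, we see that two functions with representations of dimensions $r$ and $r'$ are equal if they agree on words of length at most $r + r'$.

We claim that if $r_L(m) = r_L(m+1)$, then some function with a representation of dimension $r_L(m)$ agrees with the indicator $\1_L$ on words of length at most $m$. Let $h_x$ be the row of $H_L(m+1)$ indexed by $x$, let $\mathcal{V}$ be the span of all these rows, and let $\Pi$ denote restriction to the columns of length at most $m$. The vectors $\Pi h_x$ with $\abs{x} \leq m$ span a space $\mathcal{W}$ of dimension $r_L(m) = \dim \mathcal{V}$. Hence $\Pi$ is an isomorphism from $\mathcal{V}$ onto $\mathcal{W}$. For $u \in \mathcal{W}$ and $\abs{y} \leq m$, define
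\begin{equation*}
(M_\sigma u)(y) := (\Pi^{-1} u)(\sigma y).
\end{equation*}
For $\abs{x} \leq m$, we have $M_\sigma \Pi h_x = \Pi h_{x\sigma} \in \mathcal{W}$. In particular, $M_\sigma$ maps $\mathcal{W}$ into itself. Starting from the row of the empty word and evaluating at the column of the empty word proves the claim.

Now suppose that $r_L(n) \leq n/6$ for all large $n$. The function $r_L$ is nondecreasing and integer valued, and $r_L(2^{j+1}) < 2^j$ for large $j$. So there is $m_j \in [2^j, 2^{j+1})$ with $r_L(m_j) = r_L(m_j + 1)$. Let $g_j$ be the function supplied by the claim. The functions $g_j$ and $g_{j+1}$ agree on words of length at most $2^j$, and the dimensions of their representations sum to at most
\begin{equation*}
\frac{2^{j+1} + 2^{j+2}}{6} = 2^j.
\end{equation*}
Therefore $g_j = g_{j+1}$ for all large $j$, and this common function is $\1_L$.

It follows that the infinite matrix $(\1_L(xy))_{x,y \in \Sigma^*}$ has finite rank $r$. Each row is determined by its entries in $r$ columns that span the column space, so there are at most $2^r$ distinct rows. By the Myhill--Nerode theorem, $L$ is regular.
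\end{proof}

\end{document}
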